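\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\D}{\mathbb D}\newcommand{\B}{\mathbb B}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\fm}{\mathfrak m}\newcommand{\fh}{\mathfrak h}
\newcommand{\hO}{\widehat{\mathcal O}}
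\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\sz}{size}\DeclareMathOperator{\rk}{rk}

\title[Homology growth beyond the rank]{Homology growth beyond the rank in congruence towers of
$\SO(a,b)$ and $\Sp(a,b)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F75; Secondary 22E40, 14G22}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a cocompact arithmetic lattice in $\Sp(a,b)$, or one in $\SO(a,b)$ defined by a quadratic
form, with $b\geq2$ in the second case. We prove that along the principal congruence tower $\Gamma(N^j)$ the
torsion in $H_k$ grows subexponentially in the index for every $k<a$. The Betti numbers over all fields grow
sublinearly in the same degrees. This proves the Bergeron--Venkatesh conjecture for these towers and degrees.
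The range is unbounded at fixed real rank, and the result applies to quaternionic hyperbolic manifolds.

The proof factors homology in low degrees through that of Hermitian subgroups. For those subgroups we prove an
integral generic vanishing theorem, using the geometric Sen operator and the weak Lefschetz theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a congruence subgroup of an anisotropic semisimple group over $\Q$. Let $\mathcal X$ be the
symmetric space, and let $\delta$ be the difference between the absolute rank of the group and the rank of a
maximal compact subgroup.

\begin{conj}[Bergeron--Venkatesh]\label{conj:BV}
Let $\Gamma\supset\Gamma_1\supset\Gamma_2\supset\cdots$ be congruence subgroups with trivial intersection. Then
\[
  \frac{\log|H_k(\Gamma_j,\Z)_{\tors}|}{[\Gamma:\Gamma_j]}
\]
converges, and the limit is zero unless $\delta=1$ and $\dim\mathcal X=2k+1$.
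\end{conj}

This is \cite[Conjecture~1.3]{BV} with trivial coefficients. A companion problem asks whether
$\dim H_k(\Gamma_j,\F_\ell)/[\Gamma:\Gamma_j]$ tends to zero when $2k\neq\dim\mathcal X$, as it does with
rational coefficients \cite{DW,Luck}. The following cases of the two problems are known.

\begin{enumerate}[(a)]
\item In degree one and in higher rank, Ab\'ert--Gelander--Nikolov \cite{AGN} treated right-angled lattices. For
general lattices in higher rank simple groups, the vanishing of Betti number growth is due to Fr\k{a}czyk
\cite{Fra} for $\ell=2$ and to Fr\k{a}czyk--Mellick--Wilkens \cite{FMW} for all $\ell$. Slutsky \cite{Slu} proved
the vanishing of torsion growth.

\item For non-uniform arithmetic lattices, Ab\'ert--Bergeron--Fr\k{a}czyk--Gaboriau \cite{ABFG} proved both
statements in degrees below the $\Q$-rank. Their argument uses unipotent subgroups.

\item With $\F_p$-coefficients along a $p$-adic analytic tower, the normalized Betti numbers converge
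\cite{CE,BLLS}. For Shimura varieties, the limit is controlled by the vanishing theorems for completed cohomology
of Scholze \cite{Sch15} and He \cite{He}.
\end{enumerate}

The methods in (a) and (b) need higher rank, and the vanishing theorems in (c) need a complex structure. A
cocompact lattice in $\Sp(a,1)$ has neither. We treat these lattices, and two families of higher rank, in a range
of degrees that grows linearly with $a$.

\subsection{Growth along the tower}\label{sec:statement}

Let $F$ be a totally real field. We consider two cases.
\begin{itemize}
\item[(O)] $D=F$, and $h$ is a symmetric bilinear form on a $D$-vector space $V$.
\item[(Q)] $D$ is a totally definite quaternion algebra over $F$, and $h$ is a hermitian form on a right
$D$-vector space $V$.
\end{itemize}
Assume that $h$ is anisotropic, has signature $(a,b)$ at one real place, and is definite at the others. Here
$a\geq1$, with $b\geq2$ in case (O) and $b\geq1$ in case (Q). Let $G$ be the identity component of $\SO(a,b)$ in
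case (O), and $\Sp(a,b)$ in case (Q). Let $\Gamma\subset G$ be an arithmetic subgroup of the isometry group of
$(V,h)$. It is a cocompact lattice. A $\Gamma$-stable $\Z$-lattice in $V$ gives an embedding
$\Gamma\subset\GL_n(\Z)$, and $\Gamma(N)$ denotes the kernel of reduction modulo $N$.

\begin{thm}\label{thm:A}
For every $N\geq2$ and every $k<a$,
\[
  \lim_{j\to\infty}\frac{\log|H_k(\Gamma(N^j),\Z)_{\tors}|}{[\Gamma:\Gamma(N^j)]}=0,
  \qquad
  \lim_{j\to\infty}\ \sup_{\F}\frac{\dim_{\F}H_k(\Gamma(N^j),\F)}{[\Gamma:\Gamma(N^j)]}=0,
\]
where the supremum is over all fields.
\end{thm}

The group $\Gamma$ need not be a congruence subgroup. By Poincar\'e duality, the first limit also vanishes for
$k\geq\dim\mathcal X-a$ and the second for $k>\dim\mathcal X-a$. The theorem makes no assertion about the remaining
degrees or about arbitrary sequences of congruence subgroups.

For $a\geq2$, every cocompact lattice in $\Sp(a,1)$ has a subgroup of finite index that is conjugate to some
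$\Gamma$ as above, by the arithmeticity theorem of Corlette and Gromov--Schoen (see \cite[\S2]{EK}). These groups
have property (T), so their abelianizations are finite.

\begin{cor}
If $G=\Sp(a,1)$ with $a\geq2$, then $\log|\Gamma(N^j)^{\mathrm{ab}}|=o\bigl([\Gamma:\Gamma(N^j)]\bigr)$.
\end{cor}

\subsection{Generic vanishing for Hermitian subgroups}\label{sec:gv}

The geometric input is the following. Let $\mathbf H\subset\GL_n$ be a connected anisotropic semisimple
$\Q$-group, none of whose $\Q$-simple factors is compact over $\R$. Assume that its symmetric space is Hermitian
of complex dimension $d\geq1$. Let $\Lambda\subset\mathbf H(\R)^0\cap\GL_n(\Z)$ be a neat arithmetic subgroup.

Fix a prime $p$ and compatible primitive roots of unity $\zeta_{p^m}$. Call a linear form
$\xi\colon M_n(\Z_p)\to\Z_p$ \emph{regular} for $\mathbf H$ if its restriction to $\fh=\Lie\mathbf H_{\Q_p}$
corresponds to a regular semisimple element under the Killing form. The regular forms are the complement of the
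zero set of a nonzero polynomial, so they form an open set of full Haar measure. For $j\geq m$, the formula
\[
  \gamma\longmapsto\zeta_{p^m}^{\,\xi(\gamma-1)/p^j}
\]
defines a character on the matrices congruent to $1$ modulo $p^j$. Let $R=\Z[\zeta_{p^m}]$, and let $R(\xi)$ be
the corresponding free $R$-module of rank one.

\begin{thm}\label{thm:B}
Let $\Omega$ be a compact set of regular forms, and let $s$ satisfy $\varphi(p^s)>6d$. For every sufficiently
large $m$ there is an integer $j_0$ such that
\[
  (\zeta_{p^s}-1)^{6d}\,H_i\bigl(\Lambda(p^j)\cap\Xi,\ R(\xi)\bigr)=0
\]
for all $i<d$, all $j\geq j_0$, all $\xi\in\Omega$, and all normal subgroups $\Xi\subset\Lambda$ of finite index
prime to $p$.
\end{thm}

\subsection{Comparison with earlier work}

\emph{Vanishing theorems.}
\begin{enumerate}[(a)]
\item Caraiani--Scholze \cite{CS} proved vanishing outside the middle degree for compact unitary Shimura
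varieties, after localizing at a generic Hecke eigensystem at a prime different from the coefficient
characteristic. Genericity in Theorem~\ref{thm:B} is a condition on a deeply ramified character, and $p$-torsion
is included.

\item The geometric Sen operator of a Shimura variety was computed by Pan \cite{Pan} for modular curves and by
Rodr\'iguez Camargo \cite{RC1,RC2} in general. It is applied to completed cohomology in \cite{RC2,He,LP}. We use it
in the role that a holomorphic one-form with few zeros plays for Green--Lazarsfeld \cite{GL}. The divisor of
Lemma~\ref{lem:divisor} is a variant of Scholze's fake Hasse invariants \cite{Sch15}. Kummer sheaves on a $p$-adic
disc serve as a substitute for Artin--Schreier sheaves, as in the work of Ramero \cite{Ram}.
\end{enumerate}

\emph{Passage from subgroups.} The plan of combining estimates for stabilizers in a complex comes from
\cite{ABFG}, where the complex is the rational Tits building. Here the stabilizers are Hermitian lattices and the
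complex is built by local fillings. The construction follows the pattern of the Solomon--Tits theorem and of
Gromov's approximation of polyhedra by horizontal ones \cite{Gro}.

\subsection{Outline of the proofs}

For Theorem~\ref{thm:B}, view the locally symmetric variety as a rigid space over $\mathbb C_p$, with Sen operator
$\theta$. If $\xi(\theta(v))\neq0$ for a vector field $v$, then $R(\xi)$ restricts to a nontrivial Kummer sheaf on
small discs tangent to $v$. Hence $R(\xi)$ is locally acyclic modulo every prime $\ell\neq p$. Modulo $p$ the same
holds up to a small error after tensoring with a quotient of $\cO^+$, provided that $R/p$ is embedded in it in a
suitable way. For regular $\xi$ we find an ample divisor that avoids the zeros of $\xi\circ\theta$. Cohomology in
degrees below $d$ injects into that of the divisor, and this map factors through a neighbourhood where local
acyclicity holds.

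For Theorem~\ref{thm:A}, we construct a complex of permutation $\Gamma$-modules whose stabilizers in degree $q$
are Hermitian lattices of complex dimension at least $a-q$. It controls $H_k(\Gamma(N^j),\Z)$ for $k<a$. For a
typical character, Theorem~\ref{thm:B} applies to all but a small proportion of the cells, and Hadamard's
inequality bounds the contribution of the others.

The results that we quote are collected in \S\ref{sec:prelim}. Theorem~\ref{thm:B} is proved in
\S\ref{sec:vanishing}, the complex is constructed in \S\ref{sec:complex}, and Theorem~\ref{thm:A} is proved in
\S\ref{sec:growth}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

Let $C=\mathbb C_p$ and fix an isomorphism $\mathbb C\simeq C$. Rigid spaces are adic spaces over $C$. For a finite
local system on a projective variety we identify singular, algebraic \'etale and analytic \'etale cohomology. We
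identify $\cO_C/p$ with $\cO_{C^\flat}/p^\flat$ and normalize valuations by
$\operatorname{val}(p)=\operatorname{val}(p^\flat)=1$. The word ``almost'' refers to the maximal ideal $\fm$. We
trivialize $\Z_p(1)$.

Let $\D$ be the closed unit disc with coordinate $t$ and base point $0$, and let $\D_j=\{|t|\leq|p|^j\}$. For a
unit $u$ on a disc, let $\kappa(u)\colon\pi_1\to\Z_p$ be its Kummer character. Discs have trivial Picard group, so
every character with values in $\Z/p^k$ is the reduction of some $\kappa(u)$. The exponential and logarithm show
that a unit congruent to $1$ modulo $p^{k+2}$ is a $p^k$-th power.

\subsection{The geometric Sen operator}

\begin{enumerate}[label=\textup{(S\arabic*)},ref=\textup{(S\arabic*)}]
\item\label{S1} Let $X$ be a smooth rigid space and $\widetilde X\to X$ a pro-\'etale torsor under a compact
$p$-adic Lie group $K$. On $\widetilde X$ there is an $\hO$-linear map
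$\theta\colon T_X\otimes\hO\to\Lie K\otimes\hO$. It is compatible with morphisms of smooth rigid spaces and with
homomorphisms of groups \cite[Theorems~3.3.2 and~3.3.4]{RC1}.

\item\label{S2} For the Kummer torsor of a unit $u$ with $|u|=1$, one has $\theta=du/u$. On the torus this is the
definition, up to a sign that we fix in this way. The general case follows by pullback.

\item\label{S3} There is an integer $c\geq2$, independent of the rank, with the following property. If a continuous
representation $\rho\colon\pi_1(\D,0)\to\GL_r(\Z_p)$ is trivial modulo $p^c$, then the value of
$\theta(\partial_t)$ at the base point lies in $p^2M_r(\cO_C)$. This is the local correspondence for small
representations \cite[Theorem~3]{Fal}, \cite[Theorem~4.3]{Wang}, applied on the torus $\{|1+t|=1\}\subset\D$.

\item\label{S4} Let $X$ be the quotient of the symmetric space of $\mathbf H$ by $\Lambda$, let $X_j$ be the cover
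belonging to $\Lambda(p^j)$, and let $\widetilde X=\varprojlim X_j$. At each geometric point of $\widetilde X$,
the map $\theta$ is injective and its image is the nilradical of a parabolic subalgebra of $\fh$ over the residue
field. For Shimura varieties this is \cite[Theorem~1.1.4]{RC2}. It carries over to $X$ by \ref{S1}, because $X$
shares a finite \'etale cover with a component of a Shimura variety for $\mathbf H^{\mathrm{ad}}$.
\end{enumerate}

Each $X_j$ is smooth and projective with ample canonical bundle. For an open subset $W\subset X_j$, let
$\widetilde W$ be its preimage in $\widetilde X$.

\begin{lem}\label{lem:approx}
Let $W\subset X_j$ be a quasi-compact open subset, $f\in\hO(\widetilde W)$ and $e\geq0$. The preimage of $W$ at
some finite level has a finite affinoid cover $(W_\nu)$, with functions $f_\nu\in\cO(W_\nu)$ such that
$|f-f_\nu|\leq|p|^e$ on $\widetilde W_\nu$.
\end{lem}

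\begin{proof}
Let $x$ be a point of $\widetilde W$ and $x'$ its rank one generalization. Let $k_i$ be the completed residue field
of the image of $x'$ in $X_i$. The value of $f$ at a geometric point over $x'$ is fixed by the absolute Galois group
of $\bigcup k_i$. By the Ax--Sen--Tate theorem \cite{Ax}, it lies in the completion of $\bigcup k_i$. The local ring
at the image of $x$ has dense image in $k_i$. So there is a function $f_x$, defined near the image of $x$ at some
finite level, with $|f-f_x|<|p|^e$ at $x'$. Then $x$ lies in the open set $\{|f-f_x|\leq|p|^e\}$. The lemma follows
because the space of $\widetilde W$ is quasi-compact and has the inverse limit topology.
\end{proof}

\subsection{\'Etale cohomology of rigid spaces}

\begin{enumerate}[label=\textup{(E\arabic*)},ref=\textup{(E\arabic*)}]
\item\label{E1} A finite \'etale Galois cover of a closed disc of degree prime to $p$ is split
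\cite[Theorem~6.3.2]{Ber}. If $\cG$ is a finite local system of order prime to $p$ on an affinoid $W$, then
$H^*(W,\cG)\simeq H^*(W\times\D,\cG)$ \cite[\S6]{dJvdP}.

\item\label{E2} Affinoid perfectoid objects form a basis of the pro-\'etale site. On such an object, with ring of
integral functions $T^+$, the complex $R\Gamma(\cO^+/\varpi)$ is almost isomorphic to $T^+/\varpi$ for every nonzero
$\varpi\in\fm$ \cite[\S4]{Sch13}.

\item\label{E3} If $Y$ is smooth and proper and $\cG$ is an $\F_p$-local system, then
$R\Gamma(Y,\cG)\otimes\cO_C/p\to R\Gamma(Y,\cG\otimes\cO^+/p)$ is an almost isomorphism \cite[Theorem~5.1]{Sch13}.
\end{enumerate}

\section{Generic vanishing}\label{sec:vanishing}

We keep the notation of \S\ref{sec:gv} and \ref{S4}.

\subsection{Monodromy on small discs}

\begin{lem}\label{lem:disc}
Let $\rho\colon\pi_1(\D,0)\to\GL_n(\Z_p)$ be trivial modulo $p^{4c+4}$, and let $\Theta\in p^2M_n(\cO_C)$ be the value
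of $\theta(\partial_t)$ at the base point.
\begin{enumerate}
\item For every $j\geq0$, the restriction of $\rho$ to $\D_j$ is trivial modulo $p^j$.
\item Let $j\geq3m+4c+4$ and let $\xi\colon M_n(\Z_p)\to\Z_p$ be linear. On $\D_j$ one has
\[
  \xi(\rho-1)/p^j\equiv\kappa\bigl(\exp(\xi(\Theta)\,t/p^j)\bigr)\pmod{p^m}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $k\geq2c$ and that $\rho$ is trivial modulo $p^k$ on $\D_k$. We claim that for $i\geq2c+2$,
\begin{equation}\label{eq:step}
  \xi(\rho-1)\equiv\kappa\bigl(\exp(\xi(\Theta)t)\bigr)\pmod{p^{\min(2k,\,k+2i-2)}}\qquad\text{on }\D_{k+i}.
\end{equation}
Let $t'=t/p^k$. The function $\psi=\xi(\rho-1)/p^k$ on $\pi_1(\D_k,0)$ is a homomorphism modulo $p^k$. So
$\psi\equiv\kappa(u)$ modulo $p^k$ for a unit $u=1+u_1t'+\cdots$ of $\cO_C\langle t'\rangle$. Put
\[
  \mathsf e=(\rho-1)/p^{k-c},\qquad f=(\psi-\kappa(u))/p^{k-2c}.
\]
Let $M$ be the finite free $\Z_p$-module of functions on $\pi_1(\D_k,0)$ spanned by $1$, by $f$ and by the entries of
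$\mathsf e$. Both $\mathsf e$ and $f$ take values divisible by $p^c$, and
\begin{align*}
  \mathsf e(xg)-\mathsf e(x)&=\mathsf e(g)+\mathsf e(x)(\rho(g)-1),\\
  f(xg)-f(x)&=f(g)+p^{c-k}\,\xi\bigl(\mathsf e(x)(\rho(g)-1)\bigr).
\end{align*}
Hence right translation preserves $M$ and is trivial on $M/p^c$. By \ref{S3}, the Sen operator of $M$ along
$\partial_{t'}$ at the base point preserves $M\otimes\cO_C$. By \ref{S1} and \ref{S2}, this operator is
differentiation along $(p^k\Theta,u_1)$ on the image of $(\rho,\kappa(u))$. Apply it to $f$ and evaluate at the
identity. The functions in $M$ have integral values, so
\[
  u_1\equiv\xi(\Theta)\pmod{p^{k-2c}}.
\]
It follows that $u/\exp(\xi(\Theta)t')$ is congruent to $1$ modulo $p^{\min(k+2,\,2i)}$ on $\D_{k+i}$. It is therefore
a $p^{\min(k,\,2i-2)}$-th power there. Multiplying the resulting congruence for $\psi$ by $p^k$ gives \eqref{eq:step}.

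On $\D_j$, the right side of \eqref{eq:step} equals $p^j\kappa(\exp(\xi(\Theta)t/p^j))$. Statement (1) holds for
$j\leq4c+4$ by hypothesis. For larger $j$ it follows by induction, taking $i=2c+2$ and $k=j-i$ in \eqref{eq:step} and
letting $\xi$ vary. For (2), take $i=m+2c+2$ and $k=j-i$. Then $\min(2k,k+2i-2)\geq j+m$.
\end{proof}

The next lemma passes from single discs to families. Radii are taken in $|C^\times|$.

\begin{lem}\label{lem:family}
Let $W$ be a reduced affinoid and let $P\to W\times\{|t|\leq r'\}$ be finite \'etale, with a section over
$W\times\{0\}$. Suppose that the section extends over $\{w\}\times\{|t|\leq r'\}$ for every $w\in W(C)$. Then it
extends over $W\times\{|t|\leq r\}$ for every $r<r'$.
\end{lem}

\begin{proof}
By \'etaleness the section extends uniquely to a homomorphism $\cO(P)\to\cO(W)[[t]]$, say
$f\mapsto\sum f_it^i$. The hypothesis gives $|f_i(w)|\,r'^{\,i}\leq|f|_{\sup}$ for all $w\in W(C)$. The supremum norm
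defines the topology of $\cO(W)$, so the series converges for $|t|\leq r$.
\end{proof}

\subsection{Local acyclicity}

Fix $m\geq s\geq1$. Choose $\alpha\in\cO_{C^\flat}$ of valuation $2/(3\varphi(p^m))$, and put
\[
  \varpi=\alpha^{\varphi(p^m)},\qquad\lambda=\alpha^{p^{m-s}},\qquad\cA=\cO^+/\varpi .
\]
Here $\operatorname{val}(\varpi)=2/3$, so $\cA$ is a quotient of $\cO^+/p$. Since
$R/p=\F_p[x]/x^{\varphi(p^m)}$ with $x=\zeta_{p^m}-1$, the assignment $x\mapsto\alpha$ defines a faithfully flat
homomorphism $R/p\to\cO_C/\varpi$. It sends $\zeta_{p^s}-1$ to $\lambda$. We always make $\cA$ an $R$-algebra in this
way. The constant $2/3$ is chosen because it is not a power of $p$.

Let $\B=\{|z-1|\leq|\lambda|\}$. Let $\cK$ be the rank one $R$-local system on $\B$ with monodromy
$\zeta_{p^s}^{\kappa(z)}$.

\begin{lem}\label{lem:kummer}
Let $W$ be a smooth affinoid and let $\cG$ be a rank one $R$-local system on $W$ with finite monodromy.
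\begin{enumerate}
\item $H^*(W\times\B,(\cG\boxtimes\cK)/\ell)=0$ for every prime $\ell\neq p$.
\item $H^*(W\times\B,(\cG\boxtimes\cK)\otimes_R\cA)$ is killed by $\lambda^5$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $|\lambda|\geq|p|$, the cover $y^{p^s}=z$ of $\B$ is the disc $|y-1|^{p^s}\leq|\lambda|$. The direct image
of $R/\ell$ from this cover is $\bigoplus_{0\leq i<p^s}\cK^i/\ell$. By \ref{E1}, applied to both discs, the summand
$i=0$ carries all the cohomology.

(2) Let $\B_\infty\to\B$ be the $\Z_p$-torsor of $p$-power roots of $z$. Let $S$ be an affinoid perfectoid object over
$W$ that trivializes $\cG$, with ring of integral functions $T^+$. Then $S\times\B_\infty$ is affinoid perfectoid.
Write $z$ also for the tilted coordinate and put $w=z-1$. Since $|\lambda|\geq|p|$, the tilt is defined by
$|w|\leq|\lambda|$, and its ring of integral functions is almost equal to
\[
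  A=T^{\flat+}\bigl\langle(w/\lambda)^{1/p^\infty}\bigr\rangle
\]
\cite[\S6]{Sch12}. By \ref{E2}, the cohomology of $S\times\B$ with coefficients in $\cK\otimes_R\cA$ is almost computed
by
\begin{equation}\label{eq:two-term}
  A/\varpi\xrightarrow{\ (1+\lambda)\gamma-1\ }A/\varpi .
\end{equation}
Here $\gamma$ is a suitable generator of the Galois group. It acts by $\gamma(z^x)=\epsilon^xz^x$, where $\epsilon$ is
a generator of $\Z_p(1)\subset\cO_{C^\flat}^\times$.

Let $A_0=T^{\flat+}\langle w/\lambda\rangle$. As $x$ ranges over $\Z[1/p]\cap[0,1)$, the elements $z^x$ and the
elements $w^x$ are two bases of the same $\F_p$-vector space. Therefore
\[
  A_1=\widehat{\textstyle\bigoplus}_x\,z^xA_0=\widehat{\textstyle\bigoplus}_x\,w^xA_0
  \qquad\text{satisfies}\qquad\lambda A\subset A_1\subset A .
\]
On $z^xA_0\simeq A_0$, the operator $(1+\lambda)\gamma-1$ acts as
\[
  \bigl((1+\lambda)\epsilon^x-1\bigr)+(1+\lambda)\epsilon^x(\gamma-1).
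\]
For $x\neq0$ the valuation of $\epsilon^x-1$ lies in $p^{\Z}/(p-1)$, and that of $\lambda$ does not. So the first term
is a scalar of valuation at most $\operatorname{val}(\lambda)$. On $A_0$ the operator $\gamma-1$ is divisible by
$(\epsilon-1)/\lambda$, whose valuation $p/(p-1)-\operatorname{val}(\lambda)$ exceeds $\operatorname{val}(\lambda)$.
Thus $(1+\lambda)\gamma-1$ is invertible on $A_1[1/\lambda]$, and $\lambda$ times its inverse preserves $A_1$. Hence
$\lambda^2$ times its inverse preserves $A$, and $\lambda^2$ kills the cohomology of \eqref{eq:two-term}.

Consequently the higher direct images along $W\times\B\to W$ are killed by $\fm\lambda^2$ in degrees $0$ and $1$, and
by $\fm$ in all other degrees. By the Leray spectral sequence, $\fm\lambda^4$ kills the cohomology.
\end{proof}

Choose a disc $\B'=\{|z-1|\leq r'\}$ with $|\lambda|<r'<1$, and an integer $e$ with $|p^e\log z|\leq|p|^2$ on $\B'$.
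These choices depend only on $s$. Let $X'\to X_j$ be the cover belonging to $\Lambda(p^j)\cap\Xi$. It is Galois of degree
prime to $p$. Let $\cF$ be the local system $R(\xi)$ on $X'$.

\begin{prop}\label{prop:local}
Let $j_1\geq4c+4$, let $W\subset X_{j_1}$ be an affinoid open subset, and let $v$ be a vector field on $W$. The following
holds for all sufficiently large $m$, all $j\geq\max(j_1,3m+4c+4)$ and all $\Xi$. If
\begin{equation}\label{eq:transverse}
  |\xi(\theta(v))-1|\leq|p|^{s+e}\qquad\text{on }\widetilde W,
\end{equation}
then the preimage $W'\subset X'$ of $W$ satisfies
\[
  H^*(W',\cF/\ell)=0\quad(\ell\neq p),\qquad\lambda^5H^*(W',\cF\otimes_R\cA)=0 .
\]
\end{prop}

\begin{proof}
The derivation $v$ of $\cO(W)$ is bounded. So for some integer $\mu\geq0$, the series $\exp(p^\mu tv)$ defines a morphism
$\phi\colon W\times\D\to W$ that is the identity at $t=0$. Assume $m\geq s+e+\mu$. Then
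\[
  t=p^{j+m-s-\mu}\log z
\]
maps $\B'$ into $\D_j$. Composing with $\phi$ gives a morphism $\psi\colon W'\times\B'\to W$.

Let $w\in W'(C)$, and choose a point of $\widetilde X(C)$ above its image in $X_j$. Apply Lemma~\ref{lem:disc} to the
pullback of $\widetilde X$ along the disc $\phi(w,\cdot)$. By \ref{S1} and \eqref{eq:transverse},
$\xi(\Theta)=p^\mu(1+p^{s+e}u)$ for some $u\in\cO_C$. By Lemma~\ref{lem:disc}(1) and \ref{E1}, the disc $\D_j$ lifts to
$W'$ through $w$. On $\B'$ we have
\[
  \exp\bigl(\xi(\Theta)t/p^j\bigr)=z^{p^{m-s}}\exp(up^e\log z)^{p^m}.
\]
So by Lemma~\ref{lem:disc}(2), the $\Z/p^m$-torsor that defines $\cF$ pulls back on $\{w\}\times\B'$ to the torsor
$p^{m-s}\kappa(z)$, which defines $\cK$.

Consider the finite \'etale cover of $W'\times\B'$ that parametrizes a lift of $\psi$ to $W'$, together with an
isomorphism between the $\Z/p^m$-torsors defining the pullback of $\cF$ and $\cF\boxtimes\cK$. It has a tautological section
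along $z=1$, and we have just extended this section over each $\{w\}\times\B'$. Lemma~\ref{lem:family} gives a morphism
\[
  \Psi\colon W'\times\B\to W',\qquad\Psi(\cdot,1)=\mathrm{id},\qquad\Psi^*\cF\simeq\cF\boxtimes\cK .
\]
Pullback by $\Psi$ followed by restriction to $z=1$ is the identity. The groups in the proposition are therefore direct
summands of those in Lemma~\ref{lem:kummer}.
\end{proof}

\subsection{An ample divisor}

\begin{lem}\label{lem:divisor}
Let $\xi$ be regular. At some finite level there is a smooth very ample divisor $Y\subset X_j$ such that the linear form
$\xi\circ\theta$ on $T_X\otimes\hO$ is nonzero at every point of $\widetilde X$ above $Y$.
\end{lem}

\begin{proof}
Let $\omega$ be the canonical bundle. Through $\bigwedge^d\theta$, a basis of the dual of $\bigwedge^d\fh_C$ gives sections
$s_0,\dots,s_q$ of $\omega\otimes\hO$ on $\widetilde X$. They have no common zero by \ref{S4}. Define a norm on
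$\omega\otimes\hO$ by $\max_i\|s_i\|=1$.

The form $\xi$ vanishes on the nilradical of a parabolic subalgebra exactly when the corresponding regular semisimple element
lies in that subalgebra. There are finitely many such subalgebras, and they are defined over $C$. Choose the first basis vector
to be nonzero on the top exterior powers of their nilradicals of dimension $d$, and rescale the other basis vectors. Then
$\|s_0\|=1$ at every zero of $\xi\circ\theta$. It suffices to find, at some finite level and for arbitrarily large $k$, a
section $\sigma$ of $\omega^k$ with
\begin{equation}\label{eq:hasse}
  \|\sigma-s_0^k\|\leq|p| .
\end{equation}
Indeed, $\|s_0\|<1$ on the zero divisor of $\sigma$, and by Bertini a small perturbation of $\sigma$ makes this divisor smooth.

By Lemma~\ref{lem:approx}, some $X_j$ has a finite affinoid cover $(W_\nu)$ with sections $s_{i\nu}\in\omega(W_\nu)$ such that
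$\|s_i-s_{i\nu}\|\leq|p|$. After refining the cover, for each $\nu$ one of the $s_{i\nu}$ has norm one throughout $W_\nu$. Start
from the closure of a pluricanonical embedding of $X_j$ over $\cO_C$. By Raynaud's theory \cite{BL}, an admissible blow-up gives a
flat projective formal model $\mathfrak X$ with the following properties. The $W_\nu$ come from an open cover of $\mathfrak X$.
The $s_{i\nu}$ generate a line bundle $\cL$ extending $\omega$. For fixed $i$ they agree modulo $p\cL$ on overlaps. In
particular $\cL$ is globally generated on the special fibre.

The model carries an ample line bundle $\cM$ extending a positive power $\omega^l$. Replace $\cM$ by a power. By Fujita's
vanishing theorem \cite{Fuj}, we may assume that $\cM\otimes\cL^{k-l}$ has no higher cohomology on the special fibre for any
$k\geq l$. By cohomology and base change the same is true on $\mathfrak X$. After rescaling the identification on the generic
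fibre, $p^r\cL^l\subset\cM\subset\cL^l$ for some $r$.

Let $k\geq l$ be divisible by $p^r$. The sections $s_{0\nu}^k$ agree modulo $p^{r+1}\cL^k$, which is contained in
$p\cM\otimes\cL^{k-l}$. They therefore glue to a section of $\cL^k/(p\cM\otimes\cL^{k-l})$. By the vanishing of $H^1$, it lifts
to a section $\sigma$ of $\cL^k$. This section satisfies \eqref{eq:hasse}, and it is algebraic by GAGA.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

We may assume $\Omega=-\Omega$. We first prove the corresponding statements for cohomology modulo each prime. By compactness it
suffices to do so for $\xi$ in a neighbourhood of a given regular form $\xi_0$.

Let $Y$ be the divisor of Lemma~\ref{lem:divisor} for $\xi_0$. Near each point of $\widetilde X$ above $Y$ there is a vector field
$v$ with $\xi_0(\theta(v))$ invertible. Approximate this function by Lemma~\ref{lem:approx} and divide $v$ by the approximation. By
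quasi-compactness we obtain a level $j_1\geq4c+4$ and finitely many affinoids $W_\nu\subset X_{j_1}$ that cover the preimage of $Y$,
each with a vector field satisfying \eqref{eq:transverse} for $\xi_0$. The same vector fields satisfy \eqref{eq:transverse} for all
$\xi$ near $\xi_0$. The finitely many intersections of the $W_\nu$ are affinoid and inherit such vector fields. Take $m$, and then
$j$, so large that Proposition~\ref{prop:local} applies to all of them.

Let $Y'\subset\mathcal N\subset X'$ be the preimages of $Y$ and of $\bigcup W_\nu$. The \v Cech spectral sequence gives
\[
  H^i(\mathcal N,\cF/\ell)=0\quad(\ell\neq p),\qquad\lambda^{5(i+1)}H^i(\mathcal N,\cF\otimes_R\cA)=0 .
\]
Let $i<d$. By the weak Lefschetz theorem, $H^i(X',\cF/\ell)\to H^i(Y',\cF/\ell)$ is injective for every prime $\ell$. It factors
through the cohomology of $\mathcal N$, so $H^i(X',\cF/\ell)=0$ for $\ell\neq p$.

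For $\ell=p$, apply \ref{E3} to $\cF/p$ on $Y'$ and take the derived tensor product along $R\otimes\cO_C/p\to\cO_C/\varpi$. Since
$\cO_C/\varpi$ is flat over $R/p$, we find that
\[
  H^i(X',\cF/p)\otimes_{R/p}\cO_C/\varpi\longrightarrow H^i(Y',\cF\otimes_R\cA)
\]
is almost injective. It factors through $H^i(\mathcal N,\cF\otimes_R\cA)$, so its source is killed by $\lambda^{5d+1}$. By faithful
flatness, $(\zeta_{p^s}-1)^{6d}$ kills $H^i(X',\cF/p)$.

The ring $R/\ell$ is self-injective, and cohomology with coefficients in $R(-\xi)/\ell$ is dual to homology with coefficients in
$R(\xi)/\ell$. Let $H=H_i(\Lambda(p^j)\cap\Xi,R(\xi))$. Since $H/\ell$ embeds in homology modulo $\ell$, we have $H/\ell=0$ for
$\ell\neq p$. So $H$ is a finite module over the discrete valuation ring $\Z_p[\zeta_{p^m}]$. Moreover $H/p$ is killed by
$(\zeta_{p^s}-1)^{6d}$, whose valuation is less than that of $p$. Writing $H$ as a sum of cyclic modules shows that this element
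kills $H$. \qed

\section{A complex with Hermitian stabilizers}\label{sec:complex}

We return to the notation of \S\ref{sec:statement} and assume that $\Gamma$ is neat.

\subsection{Hermitian subspaces}

In case (O), put $E=F$ and $\langle\,,\rangle=h$. In case (Q), choose a maximal subfield $E\subset D$, which is a CM field, and write
$D=E\oplus\mathbf jE$ with $\mathbf jx=\bar x\mathbf j$ for $x\in E$. Write $h=h_E+\mathbf j\langle\,,\rangle$. Then
$\langle\,,\rangle$ is a nondegenerate alternating $E$-bilinear form, preserved by $\Gamma$. In both cases $\perp$ and ``isotropic''
refer to $\langle\,,\rangle$, while signatures refer to $h$.

Let $V_\infty=V\otimes_F\R$ at the indefinite place. Its subspaces are taken over $E\otimes_F\R$. Define a space $Z$ and an incidence
relation as follows.
\begin{itemize}
\item[(O)] $Z$ consists of the pairs $z=(Q,Q')$ of orthogonal negative definite subspaces of dimensions $2$ and $b-2$. A subspace $U$ is
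\emph{incident} to $z$ if $Q\subset U\subset Q'^\perp$.
\item[(Q)] $Z$ consists of the isotropic negative definite subspaces $z=Q$ of complex dimension $b$. A subspace $U$ is \emph{incident} to
$z$ if $Q\subset U\subset U^\perp$.
\end{itemize}
For incident $U$, put $d(U)=\dim U-\dim Q$. Then $h|_U$ has signature $(d(U),\dim Q)$ and $0\leq d(U)\leq a$.

The group $G$ acts transitively on $Z$ with compact stabilizers. Fix an invariant Riemannian metric. We say that $U$ is
\emph{$\varepsilon$-near} $z$ if it is incident to a point at distance less than $\varepsilon$ from $z$. This is an open condition on $U$,
among isotropic subspaces in case (Q). The projection $Z\to\mathcal X$ is a homogeneous bundle. Its fibre $Z_0$ is the Grassmannian of planes
in $\R^b$ in case (O) and $\Sp(b)/\mathrm U(b)$ in case (Q). So $Z_0$ is connected, and its Euler characteristic is $\lfloor b/2\rfloor$ or
$2^b$. In particular $\chi(Z_0)\neq0$.

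Let $\cP$ be the set of $E$-subspaces of $V$ whose span in $V_\infty$ is incident to some point of $Z$. For $U\in\cP$, let $U^c$ be the
$h$-orthogonal complement of the $D$-span of $U$. Let $\Gamma_U$ be the subgroup of $\Gamma$ that preserves $U$ and fixes $U^c$ pointwise.

In case (Q), the form $h|_U$ is $E$-valued, the $D$-span of $U$ is $U\oplus U\mathbf j$, and $U^\perp=U\oplus U^c$. So in both cases every
$U'\supset U$ in $\cP$ equals $U\oplus(U'\cap U^c)$. Hence
\begin{equation}\label{eq:nested}
  U\subset U'\quad\Longrightarrow\quad\Gamma_U\subset\Gamma_{U'} .
\end{equation}
By neatness, $\Gamma_U$ is an arithmetic subgroup of $\mathbf H_U=\operatorname{Res}_{F/\Q}\SO(U)$ in case (O), and of
$\mathbf H_U=\operatorname{Res}_{F/\Q}\SU(U)$ in case (Q). It is trivial if $d(U)=0$. If $d(U)\geq1$, then $\Gamma_U\subset\GL_n(\Z)$
satisfies the hypotheses of \S\ref{sec:gv}. Its symmetric space has complex dimension $d(U)$ in case (O) and $b\,d(U)$ in case (Q).

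\subsection{Local contraction}

A \emph{move} on a finite set $\cQ\subset\cP$ is a pair of inclusion-preserving maps $\alpha,\beta\colon\cQ\to\cP$ such that
\[
  U\supset\alpha(U)\subset\beta(U),\qquad d(\alpha(U))\geq d(U)-1,\qquad d(\beta(U))\geq d(U).
\]
The move carries $\cQ$ to $\beta(\cQ)$.

\begin{lem}\label{lem:contract}
For all $\varepsilon>0$ and $M\geq1$ there is $\eta\in(0,\varepsilon)$ with the following property. Let $z\in Z$, and let $\cQ\subset\cP$
consist of at most $M$ subspaces, each $\eta$-near $z$ and with $d(U)\geq1$. Then at most $a+b$ moves carry $\cQ$ to a single subspace, in
such a way that every subspace that occurs is $\varepsilon$-near $z$.
\end{lem}

\begin{proof}
Let $t=b-2$ in case (O) and $t=b$ in case (Q). Call a tuple $(x_i,y_i)_{1\leq i\leq t}$ of vectors in $V_\infty$ \emph{admissible} if the
$x_i$ are linearly independent and $y_i\perp x_1,\dots,x_i$ for all $i$, with $y_i=x_i$ in case (Q). These conditions can be solved one vector
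at a time by linear equations, so the admissible tuples in $V$ are dense among all admissible tuples. Given a subspace $U=U_0$, put
\begin{equation}\label{eq:moves}
  U_i'=U_{i-1}\cap x_i^\perp,\qquad U_i=U_i'+\operatorname{span}(y_i).
\end{equation}

First consider finitely many subspaces $U\subset V_\infty$, all incident to $z$ and with $d(U)\geq1$. Let $w_1,\dots,w_t$ be a basis of $Q'$ in
case (O) and of $Q$ in case (Q). We shall choose $x_i$ close to $w_i$. Put
\[
  T_i=\operatorname{span}(x_1,\dots,x_i,w_{i+1},\dots,w_t).
\]
Let $z_i=(Q,T_i)$ in case (O) and $z_i=T_i$ in case (Q). Suppose inductively that each $U_{i-1}$ is incident to $z_{i-1}$ and has the same
dimension as $U$.

In case (O), $U_{i-1}^\perp$ is a proper subspace of $Q^\perp$. Choose $x_i\in Q^\perp$ close to $w_i$ and outside all the $U_{i-1}^\perp$. Then
$x_i\notin T_{i-1}$, so $w_i\notin T_i$. Choose $y_i\in T_i^\perp$ with $\langle y_i,w_i\rangle\neq0$. Then $y_i\notin U_{i-1}$, and both $U_i'$
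and $U_i$ are incident to $z_i$.

In case (Q), $U_{i-1}^\perp$ is a proper subspace of $T_{i-1}^\perp$. Choose $x_i=y_i\in T_{i-1}^\perp$ close to $w_i$ and outside all the
$U_{i-1}^\perp$. Then $y_i\notin U_{i-1}$, because $U_{i-1}$ is isotropic. The subspace $U_i'$ is incident to $z_{i-1}$, and $U_i$ is incident to
$z_i$.

In both cases we may arrange that every $z_i$ is within $\varepsilon$ of $z$. At each step $x_i\notin U_{i-1}^\perp$ and $y_i\notin U_{i-1}$. So
the subspaces \eqref{eq:moves} keep their dimensions and vary continuously under small changes of $U$ and of the admissible tuple. They remain
$\varepsilon$-near $z$. So does $T_t^\perp$ in case (O), and $T_t$ remains within $\varepsilon$ of $z$ in case (Q).

As $\eta\to0$, every limit of subspaces that are $\eta$-near $z$ is incident to $z$. By compactness of Grassmannians, there is therefore an
$\eta$ such that any $M$ subspaces that are $\eta$-near $z$, with $d(U)\geq1$, admit a nonempty open set of admissible tuples with the properties
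in the last paragraph. By homogeneity $\eta$ is independent of $z$.

For the given $\cQ$, choose such a tuple in $V$. Then \eqref{eq:moves} defines $t$ moves. In case (O), all the $U_t$ lie in $T_t^\perp$, and we
finish with the move $\alpha(U)=U$, $\beta(U)=T_t^\perp$. In case (Q), all the $U_t$ contain $T_t$. Extend $x_1,\dots,x_b$ to a basis
$x_1,\dots,x_{a+b}$ of a Lagrangian subspace of $V$, and continue to apply \eqref{eq:moves} with $y_i=x_i$. These are moves, since
$U_{i-1}\not\subset x_i^\perp$ implies $x_i\notin U_{i-1}$. Every new subspace is isotropic and contains $T_t$, so it is $\varepsilon$-near $z$.
The last one is the chosen Lagrangian.
\end{proof}

\subsection{The complex}

We define an augmented complex $S$ of free abelian groups recursively, starting from $S_{-1}=\Z$. A basis element of $S_q$, called a
\emph{$q$-cell}, is a triple $\sigma=(U,\mathbf e,y)$ with the following entries.
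\begin{itemize}
\item $U\in\cP$ satisfies $d(U)\geq a-q$. It is the \emph{label} of $\sigma$.
\item $\mathbf e$ is an ordered $D$-basis of $U^c$.
\item $y=1$ if $q=0$. If $q>0$, then $y$ is a cycle in $S_{q-1}$ involving only cells whose labels contain $U$.
\end{itemize}
Put $\partial\sigma=y$. A set of cells is \emph{closed} if it contains every cell that occurs in the boundary of one of its members. The closure
of a finite set is finite.

The group $\Gamma$ permutes the cells, and the stabilizer of a cell with label $U$ is $\Gamma_U$. Indeed, an element that fixes $U$ and
$\mathbf e$ lies in $\Gamma_U$. Conversely, by \eqref{eq:nested} and induction on $q$, the group $\Gamma_U$ fixes every cell whose label contains
$U$.

\begin{prop}\label{prop:complex}
For a sufficiently fine $\Gamma$-invariant triangulation of $Z$, there is a $\Gamma$-equivariant chain map $f\colon C_{\leq a}(Z)\to S$ from the
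simplicial chains of the $a$-skeleton that preserves the augmentations.
\end{prop}

\begin{proof}
Let $\Sigma$ be a finite closed set of cells, and let $(\alpha,\beta)$ be a move on its set of labels. Put $\beta_*=\mathrm{id}$ and $\mathsf h=0$
on $S_{-1}$. For $\sigma\in\Sigma$ with label $U$, define recursively
\[
  \beta_*\sigma=\bigl(\beta(U),\,\mathbf e',\,\beta_*\partial\sigma\bigr),\qquad
  \mathsf h\sigma=\bigl(\alpha(U),\,\mathbf e'',\,\sigma-\beta_*\sigma-\mathsf h\partial\sigma\bigr),
\]
with arbitrary bases $\mathbf e'$ and $\mathbf e''$. If $\sigma$ is a $q$-cell, the definition of a move shows that these are a $q$-cell and a
$(q+1)$-cell. Thus $\beta_*$ is a chain map, and $y-\beta_*y=\partial\mathsf hy$ for every cycle $y$ supported on $\Sigma$.

Now let $y$ be a $(q-1)$-cycle, with $1\leq q\leq a$, whose support has a closure of at most $M$ cells. All their labels have $d(U)\geq1$. Suppose
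that these labels are $\eta(\varepsilon,M)$-near $z$, and apply the moves of Lemma~\ref{lem:contract}. The last cycle involves a single label, so it
is the boundary of a $q$-cell with that label. Hence $y$ bounds a chain whose support has a closure of at most $(2a+2b+2)M$ cells, all with labels
$\varepsilon$-near $z$.

Put $M_0=1$ and $M_q=(2a+2b+2)(q+1)M_{q-1}$. Put $\varepsilon_a=1$ and $\varepsilon_{q-1}=\frac12\eta(\varepsilon_q,(q+1)M_{q-1})$. Lift to $Z$ a
triangulation of the closed manifold $\Gamma\backslash Z$, so fine that simplices have diameter less than $\varepsilon_0$. We define $f$ on one simplex
$\tau$ of each orbit, by induction on $q=\dim\tau$. We require that the support of $f(\tau)$ have a closure of at most $M_q$ cells, with labels
$\varepsilon_q$-near the barycentre of $\tau$.

For $q=0$ this is possible because rational subspaces are dense in the Grassmannian, or in the Lagrangian Grassmannian in case (Q). For $q>0$, the labels
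arising from $f(\partial\tau)$ are $2\varepsilon_{q-1}$-near the barycentre, and we fill this cycle as above. Since $\Gamma$ acts freely on simplices, $f$
extends equivariantly.
\end{proof}

Let $\Sigma_0$ be the closure of the set of cells that occur in the image of $f$. It consists of finitely many $\Gamma$-orbits. For a closed set $\Sigma$,
let $\Z[\Sigma]$ be the complex that it spans in degrees $\geq0$. The following is a standard construction of Wall \cite{Wall}.

\begin{lem}\label{lem:free}
There are a bounded complex $P=\bigoplus_{\sigma\in\Sigma_0}P_\sigma$ of finite free $\Z[\Gamma]$-modules, with $\gamma P_\sigma=P_{\gamma\sigma}$, and an
equivariant map $P\to\Z[\Sigma_0]$ with the following property. For every closed $\Sigma\subset\Sigma_0$, the sum
$P_\Sigma=\bigoplus_{\sigma\in\Sigma}P_\sigma$ is a subcomplex, and it maps onto $\Z[\Sigma]$ by a quasi-isomorphism. Each $P_\sigma$ is free over the
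stabilizer of $\sigma$.
\end{lem}

\begin{proof}
We proceed by induction on the degree. Let $\sigma$ be a $q$-cell with label $U$, chosen in its orbit. The group $\Gamma_U$ is the fundamental group of a
closed aspherical manifold. Let $P_\sigma$ be a finite free resolution of $\Z$ over $\Gamma_U$, shifted by $q$. If $q>0$, let $\Sigma$ be the closure of the
support of $\partial\sigma$. It is fixed by $\Gamma_U$. The map $P_\sigma[-1]\to\Z[\Sigma]$ given by the augmentation and by $\partial\sigma$ lifts along the
surjective quasi-isomorphism $P_\Sigma\to\Z[\Sigma]$ of $\Gamma_U$-complexes. Attach $P_\sigma$ by the mapping cone of this lift, and extend equivariantly.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:growth}

Replace $\Gamma$ by the neat group $\Gamma(N^2)$. Write $N=p^uN'$, with $u\geq1$ and $p\nmid N'$. Then $\Gamma(N'^j)$ is normal of index prime to $p$ in
$\Gamma$, and $\Gamma(N^j)=\Gamma(p^{uj})\cap\Gamma(N'^j)$. So it suffices to treat the groups
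\[
  \Gamma_j=\Gamma(p^j)\cap\Xi,\qquad I_j=[\Gamma:\Gamma_j],
\]
uniformly in the normal subgroup $\Xi\subset\Gamma$ of finite index prime to $p$. All estimates below are uniform in $\Xi$. The letter $B$ denotes constants
that depend only on $\Gamma$ and on the objects of \S\ref{sec:complex}.

For a finitely generated abelian group $H$, put
\[
  \sz H=\rk H+\log_2|H_{\tors}| .
\]
This bounds the number of generators of $H$. If $H\to H'$ has finite kernel $K$, then $\sz H\leq\log_2|K|+\sz H'$.

We use Gabber's determinant estimate \cite[Lemma~1]{Sou} in the following form. Consider a complex of based free $R$-modules of total rank $r$. Suppose that
every column of its differentials has Euclidean norm at most $L\geq2$ under every complex embedding of $R$. Then each homology group has
\begin{equation}\label{eq:hadamard}
  \sz H\leq2r\,[R:\Z]\log_2L .
\end{equation}
Indeed, $H_{\tors}$ lies in the torsion of the cokernel of a differential. The order of that torsion is the norm of the ideal generated by the nonzero minors of
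maximal size. Hadamard's inequality bounds the norm of any one of these minors.

\subsection{The homology of $P$}

For a $\Gamma_j$-module $M$, write $\mathsf H_k(j,M)=H_k(P\otimes_{\Gamma_j}M)$. This is the hyperhomology of $\Gamma_j$ with coefficients in
$\Z[\Sigma_0]\otimes M$.

\begin{prop}\label{prop:small}
For $k<a$ one has $\sz\mathsf H_k(j,\Z)=o(I_j)$ as $j\to\infty$.
\end{prop}

\begin{proof}
Fix $\varepsilon\in(0,1)$. Choose $s$ with $6a^2b\log_2p\leq\varepsilon\varphi(p^s)$, and put $\pi=\zeta_{p^s}-1$. Choose representatives for the
$\Gamma$-orbits in $\Sigma_0$. Let $\Omega$ be a compact set of linear forms, of Haar probability at least $1-\varepsilon$, that are regular for $\mathbf H_U$
whenever $U$ is the label of a representative and $d(U)\geq1$. Fix $m$ so large that Theorem~\ref{thm:B} applies to these finitely many groups $\Gamma_U$, and
let $j$ be large.

Given $\xi$, call a $q$-cell with label $U$ \emph{good} if
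\[
  \pi^{6ab}\,H_i\bigl(\Gamma_j\cap\Gamma_U,R(\xi)\bigr)=0\qquad\text{for all }i<a-q .
\]
The symmetric space of $\mathbf H_U$ has complex dimension between $a-q$ and $ab$. So if $\sigma$ is a representative and $\gamma\in\Gamma$, then
Theorem~\ref{thm:B} shows that $\gamma\sigma$ is good whenever $\xi\circ\operatorname{Ad}(\gamma)\in\Omega$. Conjugation preserves Haar measure. Hence any given
cell is good with probability at least $1-\varepsilon$.

Let $\Sigma_\xi$ be the set of cells of $\Sigma_0$ whose closure consists of good cells. It is closed and $\Gamma_j$-invariant. Closures of cells in $\Sigma_0$ have
bounded size, so a given cell lies outside $\Sigma_\xi$ with probability at most $B\varepsilon$. Let $r(\xi)$ be the total rank of the free $\Z[\Gamma_j]$-complex
$P/P_{\Sigma_\xi}$. The total rank of $P$ over $\Z[\Gamma_j]$ is at most $BI_j$, so
\[
  \int r(\xi)\,d\xi\leq B\varepsilon I_j .
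\]

Let $k<a$. Filter $\Z[\Sigma_\xi]$ by degree and apply Shapiro's lemma. This shows that $\pi^{6a^2b}$ kills $H_k(P_{\Sigma_\xi}\otimes_{\Gamma_j}R(\xi))$. This
group is a subquotient of a free $R$-module of rank at most $BI_j$, and $\log_2|R/\pi|=[R:\Z]\log_2p/\varphi(p^s)$. By the choice of $s$, the logarithm of its order
is at most $B\varepsilon I_j[R:\Z]$.

The differentials of $P$ are fixed matrices over $\Z[\Gamma]$. So the differentials of $(P/P_{\Sigma_\xi})\otimes_{\Gamma_j}R(\xi)$ have columns of bounded norm, and
\eqref{eq:hadamard} applies to this complex. The long exact sequence gives
\[
  \sz\mathsf H_k(j,R(\xi))\leq B[R:\Z]\bigl(\varepsilon I_j+r(\xi)\bigr).
\]
The group $A=\Gamma_j/\Gamma_{j+m}$ embeds in $M_n(\Z/p^m)$ by $\gamma\mapsto(\gamma-1)/p^j$. As $\xi$ varies, its character is therefore uniformly distributed in the
dual group $\widehat A$. Integrating, we obtain
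\begin{equation}\label{eq:sum}
  \sum_{\chi\in\widehat A}\sz\mathsf H_k(j,R(\chi))\leq B\varepsilon\,[R:\Z]\,I_{j+m}\qquad(k<a).
\end{equation}

We have $\mathsf H_k(j+m,R)=\mathsf H_k(j,R[A])$. The module $R[A]$ has a filtration whose graded pieces are the $R(\chi)$, each occurring once. For cyclic $A$ this
comes from factoring $x^{|A|}-1$, and the general case follows by tensor products. Reducing the filtration modulo $p$ and using universal coefficients gives
\[
  [R:\Z]\dim\mathsf H_k(j+m,\F_p)\leq\sum_\chi\bigl(\sz\mathsf H_k(j,R(\chi))+\sz\mathsf H_{k-1}(j,R(\chi))\bigr).
\]
Since $\varepsilon$ was arbitrary, \eqref{eq:sum} now shows that
\begin{equation}\label{eq:modp}
  \dim\mathsf H_k(j,\F_p)=o(I_j)\qquad(k<a).
\end{equation}

Return to fixed $\varepsilon$ and $m$. The Fourier transform gives maps $R[A]\to\bigoplus_\chi R(\chi)\to R[A]$ whose composite is multiplication by $|A|$, a divisor of
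$p^{mn^2}$. So the kernel of
\[
  \mathsf H_k(j+m,\Z)\otimes R\longrightarrow\bigoplus_\chi\mathsf H_k(j,R(\chi))
\]
is killed by $p^{mn^2}$. It is generated by at most $[R:\Z]\dim\mathsf H_k(j+m,\F_p)$ elements. With \eqref{eq:sum} this gives
\[
  \sz\mathsf H_k(j+m,\Z)\leq B\varepsilon I_{j+m}+mn^2(\log_2p)\dim\mathsf H_k(j+m,\F_p).
\]
The second term is $o(I_{j+m})$ by \eqref{eq:modp}, because $m$ is fixed. Let $j\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\subsection{The homology of $\Gamma_j$}

Let $k<a$. The projection $\Gamma_j\backslash Z\to\Gamma_j\backslash\mathcal X$ induces the same map on homology as the augmentation $C_*(Z)\to\Z$. By
Proposition~\ref{prop:complex}, it factors as
\begin{equation}\label{eq:factor}
  H_k(\Gamma_j\backslash Z,\Z)\longrightarrow\mathsf H_k(j,\Z)\longrightarrow H_k(\Gamma_j,\Z).
\end{equation}

Let $g_k(j)$ be the least number of generators of $H_k(\Gamma_j,\Z)$. The bundle has fibre $Z_0$ and connected structure group. By the Serre spectral sequence, the
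cokernel of \eqref{eq:factor} is filtered by subquotients of the groups $H_{k-q-1}(\Gamma_j,H_q(Z_0,\Z))$ with $q\geq1$, where the coefficients are constant. Therefore
\[
  g_k(j)\leq\sz\mathsf H_k(j,\Z)+B\sum_{i<k}g_i(j).
\]
Proposition~\ref{prop:small} and induction on $k$ give $g_k(j)=o(I_j)$. For every field $\F$ we have $\dim_\F H_k(\Gamma_j,\F)\leq g_k(j)+g_{k-1}(j)$. This proves the
second assertion of the theorem.

Finally, the Becker--Gottlieb transfer \cite{BG} is a map $H_k(\Gamma_j,\Z)\to H_k(\Gamma_j\backslash Z,\Z)$ whose composite with \eqref{eq:factor} is multiplication by
$\chi(Z_0)\neq0$. It yields a map $H_k(\Gamma_j,\Z)\to\mathsf H_k(j,\Z)$ whose kernel is killed by $\chi(Z_0)$. Hence
\[
  \sz H_k(\Gamma_j,\Z)\leq g_k(j)\log_2\chi(Z_0)+\sz\mathsf H_k(j,\Z)=o(I_j),
\]
which proves the first assertion. \qed

\end{document}
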